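\documentclass[a4paper,10pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\begin{document}

\title{Partial regularity for mean field games with local coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study second order mean field games on the $d$-dimensional torus, with a uniformly convex Hamiltonian of quadratic growth and the local coupling $m^\alpha$. No restriction is placed on $d$ or on $\alpha>0$. We first prove a local energy estimate, and deduce that solutions are smooth wherever a scale invariant excess is small. We then identify the singular set with the set of discontinuities of the value function. Our main result is that every weak solution is smooth outside a closed set of zero $(d-2-2/\alpha)$-dimensional parabolic Hausdorff measure.
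\end{abstract}

\section{Introduction}

Mean field games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe equilibria in large populations of identical agents. In a basic model, the agents control the drift of a Brownian motion and dislike crowded places. Their value function $u$ and their density $m$ then solve
\begin{equation}\label{mfg}
\begin{cases}
-\partial_t u-\Delta u+H(Du)=m^\alpha+V(t,x) &\text{in }(0,T)\times\Tt^d,\\
\partial_t m-\Delta m-\dv\big(m\,DH(Du)\big)=0 &\text{in }(0,T)\times\Tt^d,\\
m(0)=m_0,\qquad u(T)=u_T.
\end{cases}
\end{equation}

The regularity of solutions of \eqref{mfg} is one of the oldest questions in the theory. For $H(p)=|p|^2/2$, the Hopf-Cole transformation gives smooth solutions for every $\alpha$ \cite{CLLP}. For general Hamiltonians the published results restrict $\alpha$, and the restriction becomes more severe as $d$ grows; see \cite{GPS1,GPS2,GPV,CG}, and \cite{Kong} for recent work on the stationary problem. When $H$ has quadratic growth, the range reached by Cirant and Goffi \cite{CG} is $\alpha(d-2)<2$. For arbitrary $\alpha$ there is the theory of weak solutions of Porretta \cite{Por}, and a variational counterpart \cite{CGPT}. As far as we know, it has remained open whether, for $\alpha(d-2)>2$, the weak solution is classical on any open set at all.

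In this paper we answer this question for all uniformly convex Hamiltonians with bounded Hessian. We prove that a weak solution is $C^\infty$ outside a relatively closed set $\Sigma\subset(0,T)\times\Tt^d$, and that
\[
\Pp^{\,d-2-2/\alpha}(\Sigma)=0,
\]
where $\Pp^s$ is the parabolic Hausdorff measure. Space-time has parabolic dimension $d+2$, so $\Sigma$ has codimension greater than four, however large $\alpha$ is. When $\alpha(d-2)\le2$ the set is empty, which recovers interior smoothness in the range of \cite{CG} and adds its endpoint. We do not decide whether $\Sigma$ is empty for larger $\alpha$.

Our key estimate has an analogue in the proof of the trend to equilibrium for finite state games by Gomes, Mohr and Souza \cite[Lemma 1 and Theorem 3]{GMS}. There, the Lasry-Lions duality identity bounds the integral of an energy over a time interval by the values of the solution at the endpoints. A reverse Gronwall inequality then gives decay towards the middle of the interval. We work with nested space-time cylinders in place of nested intervals, and obtain decay towards their center. In elliptic theory, estimates of this kind are known as Caccioppoli inequalities, and the absorption step goes back to \cite{Wid,GG}. The passage from a smallness criterion to a bound on the singular set follows Caffarelli, Kohn and Nirenberg \cite{CKN}.

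In \S\ref{model} we define weak solutions and record two consequences of the duality identity. Both are of a known type: the energy identity is due to Porretta \cite{Por}, and the Sobolev estimate for $m^{(1+\alpha)/2}$ goes back to \cite{LL} (see \cite{GM} for first order games). We include proofs.

In \S\ref{local} we prove the key estimate. A cylinder, unlike an interval, has a lateral boundary, and this produces a term that pairs $u$ with $Dm$ and does not appear in the energy. We control it by splitting $m$ into a caloric function and a potential of the flux. The price is a high norm of $u$, which the quadratic growth of $H$ provides. These estimates combine into the decay of a scale invariant excess.

In \S\ref{partial} we show that a small excess implies smoothness, and we characterize the regular points in terms of $m$ alone, and also in terms of $u$ alone. Here we use the lower bound on $u$ to find a scale at which its oscillation is small, in the spirit of Caffarelli's argument for elliptic systems \cite{Caf}. The main result, Theorem \ref{main}, follows. Two further consequences are given in \S\ref{last}.

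\section{The mean field model}\label{model}

In this section we fix the hypotheses and the notion of solution, and derive the global estimates that we need.

\subsection{Hypotheses and notation}

\begin{assumption}\label{aH}
$H\in C^\infty(\Rr^d)$, and $\lambda I\le D^2H\le\Lambda I$ for some $0<\lambda\le\Lambda$.
\end{assumption}

\begin{assumption}\label{aD}
$\alpha>0$, the functions $V$, $u_T$ and $m_0$ are smooth, $m_0>0$ and $\int m_0=1$.
\end{assumption}

Both assumptions are in force throughout. We may also suppose that $H(0)=0$, $DH(0)=0$ and $V\ge0$. To arrange this, replace $x$ by $x-tDH(0)$ and add a multiple of $T-t$ to $u$. This change of variables is locally bi-Lipschitz for the parabolic distance $|x-y|+|t-s|^{1/2}$, so it does not affect our conclusions. Then
\begin{equation}\label{growth}
\frac\lambda2|p|^2\le H(p)\le\frac\Lambda2|p|^2,\qquad |DH(p)|\le\Lambda|p|,\qquad p\cdot DH(p)-H(p)\ge\frac\lambda2|p|^2 .
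\end{equation}
We write
\[
f=m^\alpha+V,\qquad b=DH(Du),\qquad L=b\cdot Du-H(Du),\qquad q=1+\frac1\alpha .
\]
Thus $q>1$ is the exponent conjugate to $1+\alpha$.

Functions on $\Tt^d$ are regarded as periodic functions on $\Rr^d$. For $z=(t,x)$ we set $Q_r(z)=(t-r^2,t+r^2)\times B_r(x)$, and $Q_r=Q_r(0)$. A cylinder is \emph{interior} if its closure lies in $(0,T)\times\Rr^d$. The measure $\Pp^s$ is the Hausdorff measure defined by coverings with such cylinders, each with weight $r^s$. Infima, suprema and oscillations of functions are essential ones.

\subsection{Weak solutions}

\begin{definition}
A pair $u,m\in C([0,T];L^1(\Tt^d))$ is a weak solution of \eqref{mfg} if $m\ge0$, $u$ is bounded below,
\[
Du\in L^2,\qquad m\in L^{1+\alpha},\qquad m|Du|^2\in L^1\qquad\text{on }(0,T)\times\Tt^d,
\]
both equations hold in the sense of distributions, $m(0)=m_0$ and $u(T)=u_T$.
\end{definition}

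Under our assumptions a weak solution exists and is unique \cite{Por}; see also \cite{CP} for the periodic setting. Our proofs use neither fact. From now on $(u,m)$ is any weak solution. Note that $f\in L^q$, $mb\in L^1$ and $\int m(t)=1$.

\begin{definition}
A point of $(0,T)\times\Tt^d$ is regular if, in some neighborhood of it, $u$ and $m$ agree almost everywhere with $C^\infty$ functions and $m>0$. The set of points that are not regular is denoted by $\Sigma$.
\end{definition}

The set $\Sigma$ is relatively closed by definition.

We will often use the chain rule in the following form. Suppose that $(\partial_t+\Delta)w=F\in L^1_{loc}$ and $Dw\in L^2_{loc}$. If $\phi$ is $C^2$, with $\phi'$ and $\phi''$ bounded on an interval containing the range of $w$, then
\begin{equation}\label{chain}
(\partial_t+\Delta)\phi(w)=\phi'(w)F+\phi''(w)|Dw|^2 .
\end{equation}
If $\phi$ is only convex and $C^1$, with $\phi'$ bounded, then $(\partial_t+\Delta)\phi(w)\ge\phi'(w)F$. Both statements follow by mollifying $w$.

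The next Lemma is contained in the theory of \cite{Por}. A proof is given in the Appendix.

\begin{lemma}\label{basic}
We have $m>0$ almost everywhere, $D\sqrt m\in L^2$, and
\begin{equation}\label{enineq}
\int m_0u(0)-\int m(T)u_T\ \ge\ \iint m\,(L+f).
\end{equation}
\end{lemma}

\subsection{The duality identity}

Let $\varphi_\eps$ denote the convolution of $\varphi$, in $x$, with the heat kernel at time $\eps$, and let $\varphi^\xi(t,x)=\varphi(t,x+\xi)$. Set
\[
R_{\eps,\xi}=L-b\cdot Du_\eps^\xi+\big(H(Du)\big)_\eps^\xi .
\]
By Jensen's inequality and convexity,
\[
R_{\eps,\xi}\ge H(Du_\eps^\xi)-H(Du)-b\cdot(Du_\eps^\xi-Du)\ge0 .
\]
The Hamilton-Jacobi equation gives
\begin{equation}\label{molli}
(\partial_t+\Delta-b\cdot D)u_\eps^\xi=R_{\eps,\xi}-L-f_\eps^\xi .
\end{equation}
Since $u_\eps^\xi\in W^{1,1}(0,T;C^2)$, it is an admissible test function in the equation for $m$. Hence
\begin{equation}\label{dual}
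\int m_0u_\eps^\xi(0)-\int m(T)u_\eps^\xi(T)=\iint m\,\big(L+f_\eps^\xi-R_{\eps,\xi}\big).
\end{equation}

\begin{proposition}\label{global}
\begin{itemize}
\item[a)] Equality holds in \eqref{enineq}, and $\iint mR_{\eps,0}\to0$ as $\eps\to0$.
\item[b)] The function $g=m^{(1+\alpha)/2}$ satisfies $Dg\in L^2((0,T)\times\Tt^d)$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $f_\eps\to f$ in $L^q$, $u_\eps(0)\to u(0)$ in $L^1$, and $u_\eps(T)\to u_T$ uniformly. Take $\xi=0$ in \eqref{dual}. Then $\iint mR_{\eps,0}$ converges to the right-hand side of \eqref{enineq} minus its left-hand side. As $R_{\eps,0}\ge0$, item a) follows.

For general $\xi$, discard $R_{\eps,\xi}$ in \eqref{dual}, let $\eps\to0$, and subtract the equality in a). Add the resulting inequalities for $\xi$ and $-\xi$. With $\delta^2\varphi=\varphi^\xi+\varphi^{-\xi}-2\varphi$, we obtain
\[
\int u(0)\,\delta^2m_0-\int m(T)\,\delta^2u_T\le\iint m\,\delta^2(m^\alpha)+\iint m\,\delta^2V .
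\]
The data are smooth, so
\[
\iint(m^\xi-m)\big((m^\xi)^\alpha-m^\alpha\big)=-\iint m\,\delta^2(m^\alpha)\le C|\xi|^2 .
\]
By the Cauchy-Schwarz inequality, the integrand on the left is at least $\frac{4\alpha}{(1+\alpha)^2}|g^\xi-g|^2$. This proves b).
\end{proof}

\subsection{Change of scale}\label{scale}

Let $Q_r(z_0)$ be interior, with $z_0=(t_0,x_0)$. The functions
\[
u(t_0+r^2t,\,x_0+rx),\qquad r^{2/\alpha}m(t_0+r^2t,\,x_0+rx)
\]
solve the two equations in $Q_1$, with $H$ replaced by $r^2H(\cdot/r)$ and $V$ by $r^2V(t_0+r^2t,x_0+rx)$. The constants $\lambda$ and $\Lambda$ do not change. The following quantities are invariant under this change of scale:
\begin{align*}
A(z,r)&=r^2\Big(\fint_{Q_r(z)}m^{1+\alpha}\Big)^{1/q}, &
a(z,r)&=r^2\Big(\fint_{Q_r(z)}m\Big)^{\alpha},\\
\Omega(z,r)&=\fint_{Q_r(z)}\Big(u-\inf_{Q_r(z)}u\Big), &
v(z,r)&=r^2\sup_{Q_r(z)}V .
\end{align*}
We have $a\le A$. Moreover, each quantity is bounded by a constant times its value on any larger cylinder of comparable radius that contains $Q_r(z)$.

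\section{Local estimates}\label{local}

This section is devoted to estimates on interior cylinders. After some preliminaries we treat the Hamilton-Jacobi equation in \S\ref{hjsec}, prove the key estimate in \S\ref{keysec}, and deduce the decay of the excess in \S\ref{decaysec}. Constants depend only on $d,\alpha,\lambda,\Lambda$ and on the parameters shown as subscripts.

\subsection{Preliminary results}

We use the following classical facts \cite{LSU,Lie}. They hold for $\partial_t-\Delta$ and, reversing time, for $-\partial_t-\Delta$. The \emph{potential} of a function is its convolution with the fundamental solution $\Gamma$ of the operator in question. Here $0<\rho<R\le1$.
\begin{itemize}
\item[(P1)] If $F$ is supported in $Q_1$, the potentials of $F$ and of $\dv F$ have $L^1(Q_1)$ norm at most $C\|F\|_{L^1}$. If $k$ is the potential of $\dv F$, then $\|Dk\|_{L^p}\le C_p\|F\|_{L^p}$ for $1<p<\infty$.
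\item[(P2)] A subsolution $h\in L^1(Q_R)$ satisfies $\sup_{Q_\rho}h\le C(R-\rho)^{-d-2}\|h_+\|_{L^1(Q_R)}$. A solution is smooth, and on $Q_\rho$ we have $|Dh|+(R-\rho)|\partial_th|\le C(R-\rho)^{-d-3}\|h\|_{L^1(Q_R)}$.
\item[(P3)] (Campanato) Let $0<\beta<1$. If $\inf_c\fint_{Q_r(z)}|w-c|\le Cr^\beta$ for all small $r$, uniformly for $z$ in an open set, then $w$ is locally $\beta$-H\"older continuous in that set for the parabolic distance.
\end{itemize}

We need a standard iteration lemma \cite{GG}.

\begin{lemma}\label{gronwall}
Let $J\ge0$ be bounded on $[r_0,r_1]$, and let $n>0$. Suppose that
\[
J(\rho)\le\tfrac12J(R)+X(R-\rho)^{-n}\qquad\text{for all }r_0\le\rho<R\le r_1 .
\]
Then $J(r_0)\le C_nX(r_1-r_0)^{-n}$.
\end{lemma}

\begin{proof}
Take $\tau^n=2/3$ and $\rho_i=r_1-\tau^i(r_1-r_0)$. By induction,
\[
J(r_0)\le2^{-i}J(\rho_i)+X\big((1-\tau)(r_1-r_0)\big)^{-n}\sum_{j<i}(3/4)^j .
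\]
Let $i\to\infty$.
\end{proof}

The next Lemma compares $m$ with a caloric function. We set $O(z,r)=\inf_c\fint_{Q_r(z)}|m-c|$.

\begin{lemma}\label{fp}
If $Q_r(z)$ is interior and $0<\theta\le1/8$, then
\[
\fint_{Q_{\theta r}(z)}m\le C\fint_{Q_r(z)}m+C_\theta\,r\fint_{Q_{r/4}(z)}m|b|,\qquad
O(z,\theta r)\le C\theta\,O(z,r)+C_\theta\,r\fint_{Q_{r/4}(z)}m|b| .
\]
\end{lemma}

\begin{proof}
Rescale to $Q_1$, and let $k$ be the potential of $\dv(mb\,1_{Q_{1/4}})$. For any constant $c$, the function $m-c-k$ is caloric in $Q_{1/4}$. Apply (P2) to this function and (P1) to $k$.
\end{proof}

\subsection{Estimates for the Hamilton-Jacobi equation}\label{hjsec}

\begin{lemma}\label{hj}
Let $w\ge0$, with $w\in L^1(Q_1)$ and $Dw\in L^2(Q_1)$, solve
\[
-\partial_tw-\Delta w+H(Dw)=f\quad\text{in }Q_1,
\]
where $H$ satisfies \eqref{growth} and $0\le f\in L^q(Q_1)$.
\begin{itemize}
\item[a)] Let $\sigma=\|w\|_{L^1(Q_1)}+\|f\|_{L^1(Q_1)}$. For every $\delta\in(0,1)$,
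\[
\|w\|_{L^q(Q_{1/2})}+\|w\|_{L^{2q}(Q_{1/2})}^2\le\delta\|f\|_{L^q(Q_1)}+C_\delta(\sigma+\sigma^2).
\]
\item[b)] Let $N=\|f\|_{L^1(Q_1)}+\|w\|^2_{L^2(Q_{1/2})}$. For every $\theta\in(0,1/8]$,
\[
\int_{Q_{1/4}}|Dw|^2\le CN,\qquad
\fint_{Q_\theta}\Big(w-\inf_{Q_\theta}w\Big)\le C\theta\|w\|_{L^1(Q_1)}+C_\theta N .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Potentials and subsolutions refer here to $-\partial_t-\Delta$.

a) Let $P\ge0$ be the potential of $f1_{Q_1}$. Since $H\ge0$, the function $w-P$ is a subsolution. By (P2), $w\le P+C\sigma$ in $Q_{7/8}$. The part of $\Gamma$ with time lag less than $\delta$ has $L^1$ norm $\delta$, and the remaining part is bounded. Also $\int P(t,x)\,dx\le\|f\|_{L^1(Q_1)}$ for all $t$. Therefore
\begin{equation}\label{wq}
\|w\|_{L^q(Q_{7/8})}\le\delta\|f\|_{L^q(Q_1)}+C_\delta\sigma,\qquad
\sup_{|t|<(3/4)^2}\int_{B_{3/4}}w(t)\le C\sigma .
\end{equation}

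Let $w_n=\min(w,n)$ and $\phi(s)=\int_0^s\min(y,n)^{2q-2}dy$. The function $\phi$ is convex, so
\[
(-\partial_t-\Delta)\phi(w)\le w_n^{2q-2}\big(f-H(Dw)\big).
\]
Take $1/2\le\rho<R\le3/4$, and test with a cutoff between $Q_\rho$ and $Q_R$. Using \eqref{growth} and $\phi(w)\le w\,w_n^{2q-2}$, we get
\begin{equation}\label{power}
\int_{Q_\rho}|D(w_n^q)|^2\le C\int_{Q_R}\Big(f+\frac{w}{(R-\rho)^2}\Big)w_n^{2q-2}.
\end{equation}
For $0\le G\in H^1(B_\rho)$ we have, uniformly in $\rho\in[1/2,3/4]$,
\[
\int_{B_\rho}G^2\le\delta\int_{B_\rho}|DG|^2+C_\delta\Big(\int_{B_\rho}G^{1/q}\Big)^{2q}.
\]
This follows from the compactness of the embedding of $H^1$ in $L^2$, together with the interpolation of $L^1$ between $L^{1/q}$ and $L^2$. Apply it to $G=w_n^q(t)$ and integrate in $t$. By \eqref{wq}, \eqref{power} and Young's inequality,
\[
\int_{Q_\rho}w_n^{2q}\le\frac12\int_{Q_R}w_n^{2q}+C\delta^q\Big(\|f\|^q_{L^q(Q_1)}+\frac{\|w\|^q_{L^q(Q_{7/8})}}{(R-\rho)^{2q}}\Big)+C_\delta\sigma^{2q}.
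\]
We apply Lemma \ref{gronwall} and let $n\to\infty$. This gives
\[
\|w\|^2_{L^{2q}(Q_{1/2})}\le C\delta\big(\|f\|_{L^q(Q_1)}+\|w\|_{L^q(Q_{7/8})}\big)+C_\delta\sigma^2 .
\]
Together with \eqref{wq}, and after renaming $\delta$, this is a).

b) Let $\psi(s)=s-1+e^{-s}$. For $s\ge0$ we have $0\le\psi\le s^2/2$, $\psi',\psi''\ge0$ and $\psi'+\psi''=1$. By \eqref{chain},
\[
(-\partial_t-\Delta)\psi(w)+\psi'(w)H(Dw)+\psi''(w)|Dw|^2=\psi'(w)f .
\]
Testing with a cutoff between $Q_{1/4}$ and $Q_{1/2}$ gives the first estimate.

Let $k$ be the potential of $(f-H(Dw))1_{Q_{1/4}}$, and let $h=w-k$. Then $\|k\|_{L^1(Q_1)}\le CN$, and $h$ is caloric in $Q_{1/4}$. By (P2),
\begin{equation}\label{hosc}
|h-h(0)|\le C\theta\big(\|w\|_{L^1(Q_1)}+N\big)\quad\text{in }Q_\theta .
\end{equation}
Now let $\chi(s)=(1-e^{-\Lambda s})/\Lambda$, so that $s-\Lambda s^2/2\le\chi(s)\le s$. We have
\[
(-\partial_t-\Delta)\chi(w)=e^{-\Lambda w}\big(f-H(Dw)+\Lambda|Dw|^2\big)\ge0 .
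\]
Hence $h-\chi(w)$ is a subsolution in $Q_{1/4}$, and its $L^1$ norm is at most $CN$. By (P2), $w\ge\chi(w)\ge h-CN$ in $Q_{1/8}$. On the other hand, $\fint_{Q_\theta}w\le\fint_{Q_\theta}h+C_\theta N$. These two bounds and \eqref{hosc} give the second estimate.
\end{proof}

Applying item a) to $u-\inf u$, we see in particular that $u\in L^{2q}_{loc}((0,T)\times\Rr^d)$.

\subsection{A key estimate}\label{keysec}

We first localize the energy identity.

\begin{lemma}\label{localid}
For every $\eta\in C_c^\infty((0,T)\times\Rr^d)$ and every $c\in\Rr$,
\begin{equation}\label{lid}
\iint\eta\,m\,(L+f)=\iint(u-c)\Big[m\,(\partial_t\eta-\Delta\eta-b\cdot D\eta)-2Dm\cdot D\eta\Big].
\end{equation}
\end{lemma}

\begin{proof}
Test the equation for $m$ with $\eta(u_\eps-c)$. Use \eqref{molli}, and integrate the term $2mDu_\eps\cdot D\eta$ by parts. The result is \eqref{lid}, with $L+f_\eps-R_{\eps,0}$ in place of $L+f$ and with $u_\eps$ in place of $u$.

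The left-hand side converges by Proposition \ref{global} a). The functions $m$, $mb$ and $Dm=2\sqrt m\,D\sqrt m$ are products of $\sqrt m\in L^{2(1+\alpha)}$ with functions in $L^2$. So they belong to the dual of $L^{2q}$. Since $u_\eps\to u$ in $L^{2q}_{loc}$, the right-hand side converges as well.
\end{proof}

The right-hand side of \eqref{lid} involves only the region where $\eta$ is not constant. It plays the role of the endpoint terms in \cite[Lemma 1]{GMS}.

\begin{proposition}\label{key}
Let $1<s\le1+\alpha$, with conjugate exponent $s'$. If $Q_r(z)$ is interior and $c\in\Rr$, then
\[
r^2\fint_{Q_{r/2}(z)}m\big(|Du|^2+m^\alpha\big)\le C_s\Big(\fint_{Q_r(z)}m^s\Big)^{\frac1s}
\Big[\Big(\fint_{Q_r(z)}|u-c|^{s'}\Big)^{\frac1{s'}}+\Big(\fint_{Q_r(z)}|u-c|^{2s'}\Big)^{\frac1{s'}}\Big].
\]
\end{proposition}

\begin{proof}
We rescale to $Q_1$, write $w=u-c$, and assume that the right-hand side is finite. Norms without a domain are taken on $Q_1$. Let
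\[
J(\rho)=\int_{Q_\rho}m\big(|Du|^2+m^\alpha\big),
\]
and let $p$ be the exponent conjugate to $2s'$, that is, $\frac1p=\frac12+\frac1{2s}$. Fix $1/2\le\rho<R\le1$ and put $\ell=R-\rho$. By H\"older's inequality,
\begin{equation}\label{flux}
\|mb\|_{L^p(Q_R)}\le\Lambda\|m\|_{L^s}^{1/2}J(R)^{1/2}.
\end{equation}

Let $k$ be the potential of $\dv(mb\,1_{Q_R})$ for $\partial_t-\Delta$. Then $h=m-k$ is caloric in $Q_R$. By (P1) and (P2),
\[
\|Dk\|_{L^p}\le C_s\|mb\|_{L^p(Q_R)},\qquad
\sup_{Q_{\rho+\ell/2}}|Dh|\le C\ell^{-d-3}\big(\|m\|_{L^1}+\|mb\|_{L^1(Q_R)}\big).
\]
We use \eqref{lid} with a cutoff $\eta$ between $Q_\rho$ and $Q_{\rho+\ell/2}$, and write $Dm=Dh+Dk$. As $L\ge\frac\lambda2|Du|^2$ and $f\ge m^\alpha$,
\begin{align*}
J(\rho)&\le C\int_{Q_{\rho+\ell/2}}|w|\Big[\ell^{-2}m+\ell^{-1}\big(m|b|+|Dk|+|Dh|\big)\Big]\\
&\le C_s\ell^{-d-4}\Big(\|w\|_{L^{s'}}\|m\|_{L^s}+\|w\|_{L^{2s'}}\|mb\|_{L^p(Q_R)}\Big).
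\end{align*}
By \eqref{flux} and Young's inequality,
\[
J(\rho)\le\tfrac12J(R)+C_s\ell^{-2d-8}\|m\|_{L^s}\big(\|w\|_{L^{s'}}+\|w\|^2_{L^{2s'}}\big).
\]
Lemma \ref{gronwall} completes the proof.
\end{proof}

\subsection{Decay of the excess}\label{decaysec}

\begin{proposition}\label{decay}
There exist $\theta\in(0,1/8]$, $K_1,K_2\ge1$ and $\eps_0>0$ such that the excess
\[
E=A+K_1\Omega+K_2(a+v)
\]
has the following property. If $Q_r(z)$ is interior and $E(z,r)\le\eps_0$, then $E(z,\theta r)\le\frac12E(z,r)$.
\end{proposition}

\begin{proof}
We rescale to $Q_1$. We omit the arguments when they are $(0,1)$, and write $A(\theta)$ for $A(0,\theta)$, and so on. Let $X=A+\Omega+a+v$, and suppose that $X\le1$.

We have $\|f\|_{L^q(Q_1)}\le C(A+v)$ and, for every $\delta\in(0,1)$,
\begin{equation}\label{fone}
\|f\|_{L^1(Q_1)}\le\delta A+C_\delta(a+v).
\end{equation}
Indeed, \eqref{fone} follows from Jensen's inequality if $\alpha\le1$, and from the interpolation of $L^\alpha$ between $L^1$ and $L^{1+\alpha}$ if $\alpha>1$. Let $w=u-\inf_{Q_1}u$. Lemma \ref{hj} a) and \eqref{fone} give, for every $\delta\in(0,1)$,
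\begin{equation}\label{B}
B:=\|w\|_{L^q(Q_{1/2})}+\|w\|^2_{L^{2q}(Q_{1/2})}\le\delta A+C_\delta(\Omega+a+v).
\end{equation}
In particular $B\le CX$. Proposition \ref{key} on $Q_{1/2}$, with $s=1+\alpha$, yields
\begin{equation}\label{energy}
\int_{Q_{1/4}}m\big(|Du|^2+m^\alpha\big)\le CA^{1/\alpha}B .
\end{equation}

Let $\theta\le1/8$. We estimate $A(\theta)$, $a(\theta)$ and $\Omega(\theta)$ in turn. Since $1/\alpha=q-1$, \eqref{energy} gives $A(\theta)^q\le C_\theta A^{q-1}B$. By Young's inequality, $A(\theta)\le\frac1{16}A+C_\theta B$. Choosing $\delta$ in \eqref{B} in terms of $\theta$, we get
\begin{equation}\label{dA}
A(\theta)\le\tfrac18A+M_\theta(\Omega+a+v)
\end{equation}
for some constant $M_\theta\ge1$.

Next, \eqref{energy} and the Cauchy-Schwarz inequality give $\int_{Q_{1/4}}m|b|\le CA^{1/\alpha}B^{1/2}$. By Lemma \ref{fp},
\begin{equation}\label{da}
a(\theta)\le C_0\theta^2a+C_\theta X^{1+\alpha/2}.
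\end{equation}

Finally, let $\tau=\frac{q-1}{2q-1}>0$. By interpolation,
\[
\|w\|^2_{L^2(Q_{1/2})}\le\|w\|_{L^1(Q_{1/2})}^{2\tau}\|w\|_{L^{2q}(Q_{1/2})}^{2(1-\tau)}\le CX^{1+\tau}.
\]
Lemma \ref{hj} b) and \eqref{fone} then show that, for every $\delta\in(0,1)$,
\begin{equation}\label{dO}
\Omega(\theta)\le C_0\theta\,\Omega+\delta A+M_{\theta,\delta}(a+v)+C_\theta X^{1+\tau}.
\end{equation}

The constant $C_0\ge1$ does not depend on $\theta$ or $\delta$. We choose, in this order,
\[
\theta=\frac1{8C_0},\qquad K_1=8M_\theta,\qquad\delta=\frac1{8K_1},\qquad K_2=8(M_\theta+K_1M_{\theta,\delta}).
\]
Note that $v(\theta)\le\theta^2v$ and $X\le E$. Combining \eqref{dA}, \eqref{da} and \eqref{dO}, we obtain
\[
E(\theta)\le\tfrac14E+CE^{1+\min(\tau,\alpha/2)}\qquad\text{whenever }E\le1 .
\]
It remains to take $\eps_0$ small.
\end{proof}

\section{Partial regularity}\label{partial}

We now prove the main result. In \S\ref{smallsec} we show that a small excess implies smoothness. In \S\ref{goodsec} we remove the smallness of $\Omega$ from the hypotheses, and in \S\ref{mainsec} we estimate the singular set. In the proofs of this section, constants may depend on the solution.

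\subsection{Small excess implies smoothness}\label{smallsec}

\begin{theorem}\label{epsreg}
There exists $\eps_1>0$, depending only on $d,\alpha,\lambda,\Lambda$, with the following property. If $Q_{r_0}(z_0)$ is interior and $(A+\Omega+v)(z_0,r_0)\le\eps_1$, then $z_0$ is regular.
\end{theorem}

\begin{proof}
We rescale to $Q_1$. The estimates below are uniform for $z$ in a neighborhood of the origin and for small $r$. We shrink this neighborhood finitely many times.

\medskip
\emph{Step 1: $u$ is H\"older continuous.} If $\eps_1$ is small, then $E(z,1/2)\le\eps_0$ for all $z\in Q_{1/2}$. Iterating Proposition \ref{decay}, we find $\beta\in(0,1)$ such that
\begin{equation}\label{morrey}
A(z,r)+\Omega(z,r)\le Cr^\beta .
\end{equation}
By (P3), $\osc_{Q_r(z)}u\le Cr^\beta$.

\medskip
\emph{Step 2: $m$ is H\"older continuous.} Let $\mu(r)=1+\fint_{Q_r(z)}m$. Take $\tau=\min(\alpha\beta/4,1/2)$, and define $s$ by $\frac1s=1-\tau+\frac\tau{1+\alpha}$. By interpolation and \eqref{morrey},
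\[
\Big(\fint_{Q_r(z)}m^s\Big)^{1/s}\le\mu(r)\big(r^{-2}A(z,r)\big)^{\tau/\alpha}\le C\mu(r)\,r^{-\beta/2}.
\]
With this $s$, Proposition \ref{key} and Step 1 give $r^2\fint_{Q_{r/2}(z)}m|Du|^2\le C\mu(r)r^{\beta/2}$. Hence
\begin{equation}\label{smallflux}
r\fint_{Q_{r/4}(z)}m|b|\le C\mu(r)\,r^{\beta/4}.
\end{equation}
By Lemma \ref{fp}, $\mu(\theta r)\le(C+C_\theta r^{\beta/4})\mu(r)$. Fix $\theta$ with $2C\le\theta^{-\beta/8}$. For small $r$ we then have $\mu(\theta r)\le\theta^{-\beta/8}\mu(r)$, and therefore $\mu(r)\le Cr^{-\beta/8}$.

We insert this bound in \eqref{smallflux}. The second inequality of Lemma \ref{fp} becomes
\[
O(z,\theta r)\le C\theta\,O(z,r)+C_\theta r^{\beta/8}.
\]
Choosing $\theta$ with $C\theta\le\frac12\theta^{\beta/8}$ and iterating, we get $O(z,r)\le Cr^{\beta/8}$. By (P3), $m$ is H\"older continuous, and so is $f$.

\medskip
\emph{Step 3: $Du$ is bounded.} Suppose that $u$ is $\gamma$-H\"older continuous, with $\gamma<1$. Since $f$ is bounded, Lemma \ref{hj} b) at scale $r$ reads
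\[
\Omega(z,\theta r)\le C\theta\,\Omega(z,r)+C_\theta r^{2\gamma},\qquad\int_{Q_{r/4}(z)}|Du|^2\le Cr^{d+2\gamma}.
\]
Iterating the first inequality as in Step 2, we see that $u$ is H\"older continuous with exponent $\min(2\gamma,3/4)$. After finitely many repetitions we may take $\gamma=3/4$. The second inequality then gives
\[
\int_{Q_r(z)}|f-H(Du)|\le Cr^{d+3/2}.
\]
Near the origin, $u$ is the sum of a caloric function and the potential of $f-H(Du)$, cut off to a small cylinder. We have $|D\Gamma(t,x)|\le C(|x|+|t|^{1/2})^{-d-1}$. Summing over dyadic shells, the gradient of the potential is bounded by $C\sum_j2^{-j/2}$.

\medskip
\emph{Step 4: smoothness.} The rest is linear interior theory for the heat equation \cite{LSU,Lie}. As $f-H(Du)$ is bounded, $Du$ is H\"older continuous. By Schauder's estimates, so are $D^2u$ and $\partial_tu$. As $mb$ is H\"older continuous, so is $Dm$. Then $m$ is a classical solution of
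\[
\partial_tm-\Delta m=b\cdot Dm+m\dv b .
\]
If $m$ vanished at a point of this neighborhood, the strong maximum principle would make it vanish on a set of positive measure, contrary to Lemma \ref{basic}. So $m>0$, and $m^\alpha$ is as regular as $m$. Applying Schauder's estimates to the two equations in turn, we conclude that $u$ and $m$ are $C^\infty$.
\end{proof}

\subsection{Characterization of the regular points}\label{goodsec}

\begin{theorem}\label{charac}
For $z_0\in(0,T)\times\Tt^d$, the following are equivalent:
\begin{itemize}
\item[(a)] $z_0$ is regular;
\item[(b)] $\osc_{Q_r(z_0)}u\to0$ as $r\to0$;
\item[(c)] $r^{2+2/\alpha}\fint_{Q_r(z_0)}m^{1+\alpha}\to0$ as $r\to0$, that is, $A(z_0,r)\to0$.
\end{itemize}
\end{theorem}

The proof rests on the next Lemma, which holds even if $u$ is unbounded near $z_0$.

\begin{lemma}\label{goodscale}
If $A(z_0,r)\to0$ as $r\to0$, then $\liminf_{r\to0}\Omega(z_0,r)=0$.
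\end{lemma}

\begin{proof}
Let $z_0=(t_0,x_0)$, and extend $f$ by zero for $t\notin(0,T)$. The function $\rho^{-d}\int_{Q_\rho(z_0)}f$ is bounded on $(0,\infty)$, by periodicity, and it tends to $0$ as $\rho\to0$. Splitting $\Rr^d$ into dyadic annuli, we deduce that
\begin{equation}\label{kappa}
\kappa(r):=r^{-d}\int_{|t-t_0|<4r^2}\int_{\Rr^d}f(t,y)\,e^{-|y-x_0|^2/(160r^2)}\,dy\,dt\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

Fix $0<\tau_0<\min(1,T-t_0)$. For $0<\tau\le\tau_0$, let $\gamma_\tau$ be the Gaussian measure $\Gamma(\tau,y-x_0)\,dy$, and set
\[
\langle Z\rangle_\tau=\int_{\Rr^d}Z(t_0+\tau,\cdot)\,d\gamma_\tau .
\]
If $Z\in C([0,T];L^1(\Tt^d))$ and $(\partial_t+\Delta)Z\in L^1$, then $\frac d{d\tau}\langle Z\rangle_\tau=\langle(\partial_t+\Delta)Z\rangle_\tau$. Since $\int_{r^2}^{4r^2}\langle f\rangle_s\,ds\le C\kappa(r)$, it follows from \eqref{kappa} that
\[
\Theta(\tau):=1+\int_\tau^{\tau_0}\langle f\rangle_s\,ds=o\big(\log(1/\tau)\big)\qquad\text{as }\tau\to0 .
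\]

\emph{Choice of the scale.} The Hamilton-Jacobi equation gives
\[
\langle u\rangle_\tau+\int_\tau^{\tau_0}\langle H(Du)\rangle_s\,ds\le C\Theta(\tau).
\]
As $u$ is bounded below and $H\ge0$, each of the two terms is at most $C\Theta(\tau)$. Let $Y=e^{-\Lambda u}$. By \eqref{chain} and \eqref{growth},
\begin{equation}\label{Y}
(\partial_t+\Delta)Y\ge0,\qquad(\partial_t+\Delta)Y^2\ge3|DY|^2 .
\end{equation}
Thus $\frac d{d\tau}\log\langle Y^2\rangle_\tau\ge3\langle|DY|^2\rangle_\tau/\langle Y^2\rangle_\tau$. By Jensen's inequality, $\log\langle Y^2\rangle_\tau\ge-2\Lambda\langle u\rangle_\tau\ge-C\Theta(\tau)$. Altogether,
\[
\int_\tau^{\tau_0}W(s)\,ds=o\big(\log(1/\tau)\big),\qquad\text{where}\quad
W(s)=\langle|Du|^2\rangle_s+\frac{\langle|DY|^2\rangle_s}{\langle Y^2\rangle_s}.
\]
So there are $\tau_n\to0$ such that $u(t_0+\tau_n)\in H^1(\Tt^d)$ and $\tau_nW(\tau_n)\to0$.

Write $t_n=t_0+\tau_n$ and $c_n=\langle u\rangle_{\tau_n}$, and let $\|\cdot\|_n$ be the norm of $L^2(\gamma_{\tau_n})$. The Gaussian Poincar\'e inequality states that $\mathrm{Var}_{\gamma_\tau}(\varphi)\le2\tau\int|D\varphi|^2d\gamma_\tau$. It gives
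\[
\|u(t_n)-c_n\|_n\to0,\qquad\big\|Y(t_n)/\langle Y\rangle_{\tau_n}-1\big\|_n\to0 .
\]
By Chebyshev's inequality there are points at which both differences tend to zero. Hence $e^{\Lambda c_n}\langle Y\rangle_{\tau_n}\to1$, and
\begin{equation}\label{slice}
\|u(t_n)-c_n\|_n+\big\|e^{\Lambda c_n}Y(t_n)-1\big\|_n\to0 .
\end{equation}

\emph{Propagation to a cylinder.} Let $r_n=\sqrt{\tau_n}/2$ and $(t,x)\in Q_{r_n}(z_0)$. Then $\frac34\tau_n<t_n-t<\frac54\tau_n$ and $|x-x_0|<\sqrt{\tau_n}$. It follows that the density of $\Gamma(t_n-t,y-x)\,dy$ with respect to $\gamma_{\tau_n}$ is uniformly bounded in $L^2(\gamma_{\tau_n})$. Therefore
\[
\big|e^{(t_n-t)\Delta}\varphi(x)\big|\le C\|\varphi\|_n .
\]
We now use Duhamel's formula for $Y$ and for $u$ between the times $t$ and $t_n$. By \eqref{Y}, \eqref{slice} and $H\ge0$, we have almost everywhere in $Q_{r_n}(z_0)$, with uniform errors,
\[
e^{\Lambda c_n}Y\le1+o(1),\qquad u\le c_n+o(1)+P_n,\qquad\text{where}\quad P_n(t)=\int_t^{t_n}e^{(s-t)\Delta}f(s)\,ds .
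\]
The first inequality says that $\inf_{Q_{r_n}(z_0)}u\ge c_n-o(1)$. For the second, note that if $s\le t_n$, then
\[
\int_{Q_{r_n}(z_0)\cap\{t<s\}}\Gamma(s-t,y-x)\,dx\,dt\le Cr_n^2\,e^{-|y-x_0|^2/(160r_n^2)} .
\]
This is clear for $|y-x_0|\le2r_n$, and otherwise it follows from $|y-x|\ge|y-x_0|/2\ge r_n$ and $s-t\le5r_n^2$. By Fubini's theorem, $\fint_{Q_{r_n}(z_0)}P_n\le C\kappa(r_n)\to0$. We conclude that $\Omega(z_0,r_n)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charac}]
Clearly (a) implies (b). Suppose that (b) holds, and let $\omega(r)=\osc_{Q_r(z_0)}u$. Proposition \ref{key}, with $s=1+\alpha$, gives
\[
A(z_0,r/2)^q\le CA(z_0,r)^{q-1}\big(\omega(r)+\omega(r)^2\big).
\]
By Young's inequality, $A(z_0,r/2)\le\frac12A(z_0,r)+o(1)$, and (c) follows. Finally, suppose that (c) holds. Since $v(z_0,r)\to0$, Lemma \ref{goodscale} provides a radius at which Theorem \ref{epsreg} applies. This gives (a).
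\end{proof}

\subsection{The size of the singular set}\label{mainsec}

We can now state the main result.

\begin{theorem}\label{main}
Suppose that Assumptions \ref{aH} and \ref{aD} hold, and let $(u,m)$ be a weak solution of \eqref{mfg}. Then $u$ and $m$ are $C^\infty$, and $m>0$, outside the relatively closed set $\Sigma\subset(0,T)\times\Tt^d$. If $\alpha(d-2)\le2$, then $\Sigma$ is empty. If $\alpha(d-2)>2$, then
\[
\Pp^{\,d-2-2/\alpha}(\Sigma)=0 .
\]
\end{theorem}

One more Lemma is needed. Recall that $g=m^{(1+\alpha)/2}$, and note that $d-2-2/\alpha=d-2q$. Set
\[
e(z,r)^2=r^{2q-d}\int_{Q_r(z)}|Dg|^2 .
\]

\begin{lemma}\label{gradient}
If $e(z_0,r)\to0$ as $r\to0$, then $A(z_0,r)\to0$.
\end{lemma}

\begin{proof}
Fix an interior cylinder $Q_{\rho_0}(z_0)$ and let $r<\rho_0$. Put $I=(t_0-r^2,t_0+r^2)$, and let $\bar g_\rho(t)$ be the mean of $g(t,\cdot)$ on $B_\rho(x_0)$. For $r\le\rho\le\rho_0$ we have $I\times B_\rho(x_0)\subset Q_\rho(z_0)$. So the Poincar\'e inequality in $x$ gives
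\[
\Big(\int_I\fint_{B_\rho(x_0)}|g-\bar g_\rho|^2\Big)^{1/2}+\|\bar g_{\rho/2}-\bar g_\rho\|_{L^2(I)}\le C\rho^{1-q}e(z_0,\rho).
\]
We sum over $\rho=2^jr$ for $0\le j\le n$, where $\rho_0/2<2^nr\le\rho_0$. The norm $\|\bar g_{2^nr}\|_{L^2(I)}$ is bounded independently of $r$. Therefore
\[
A(z_0,r)^{q/2}=2^{-1/2}r^{q-1}\Big(\int_I\fint_{B_r(x_0)}g^2\Big)^{1/2}\le C\sum_{j=0}^n2^{-j(q-1)}e(z_0,2^jr)+Cr^{q-1}.
\]
Since $q>1$, the right-hand side tends to zero with $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s=d-2q$. By Theorem \ref{charac} and Lemma \ref{gradient},
\[
\Sigma\subset\bigcup_{n\ge1}S_n,\qquad S_n=\Big\{z:\ \limsup_{r\to0}\,r^{-s}\int_{Q_r(z)}|Dg|^2>\frac1n\Big\}.
\]
By Proposition \ref{global} b), $|Dg|^2$ is integrable. If $s\le0$, every $S_n$ is therefore empty.

Suppose that $s>0$, and let $U$ be an open set containing $S_n$. Each $z\in S_n$ is the center of arbitrarily small cylinders $Q_r(z)\subset U$ with $r^s\le n\int_{Q_r(z)}|Dg|^2$. Vitali's covering lemma gives
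\[
\Pp^s(S_n)\le Cn\int_U|Dg|^2 .
\]
In particular $\Pp^s(S_n)$ is finite. As $s<d+2$, the set $S_n$ has Lebesgue measure zero. So $U$ can be chosen to make the right-hand side arbitrarily small, and $\Pp^s(S_n)=0$.
\end{proof}

\section{Further consequences}\label{last}

We end with an integrability criterion at the scale invariant exponent, and with a bound on the time slices $\Sigma_t=\{x:(t,x)\in\Sigma\}$.

\begin{corollary}
If $m^{\alpha(d+2)/2}$ is integrable near $z_0$, then $z_0$ is regular.
\end{corollary}

\begin{proof}
If $q\le(d+2)/2$, H\"older's inequality gives
\[
A(z_0,r)\le C\Big(\int_{Q_r(z_0)}m^{\alpha(d+2)/2}\Big)^{2/(d+2)}\to0 .
\]
Otherwise $A(z_0,r)\le Cr^{2-(d+2)/q}\to0$. In both cases Theorem \ref{charac} applies.
\end{proof}

\begin{corollary}
For almost every $t$, the set $\Sigma_t$ is empty if $\alpha(d-4)\le2$, and has zero $(d-4-2/\alpha)$-dimensional Hausdorff measure if $\alpha(d-4)>2$.
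\end{corollary}

\begin{proof}
We may assume that $s=d-2q>0$. For each $n$, cover $\Sigma$ by cylinders $Q_{r_i}(t_i,x_i)$ with $\sum_ir_i^s\le2^{-n}$. The function
\[
\varphi_n(t)=\sum_{i:\,|t-t_i|<r_i^2}r_i^{s-2}
\]
has integral at most $2^{1-n}$, so $\varphi_n\to0$ almost everywhere. The balls $B_{r_i}(x_i)$ that occur in this sum cover $\Sigma_t$. This proves the claim when $s>2$. When $s\le2$ each term is at least $1$, so $\varphi_n(t)<1$ forces $\Sigma_t$ to be empty.
\end{proof}

\appendix

\section{Auxiliary Results}

\begin{proof}[Proof of Lemma \ref{basic}]
The function $m_\eps$ is positive, belongs to $W^{1,1}(0,T;C^2)$, and solves
\[
\partial_tm_\eps-\Delta m_\eps=\dv(mb)_\eps .
\]
Let $K=m|b|^2\in L^1$. By the Cauchy-Schwarz inequality, $|(mb)_\eps|^2\le m_\eps K_\eps$. Limits as $\eps\to0$ are taken along a sequence for which the mollified functions converge almost everywhere. We use dominated convergence with majorants that converge in $L^1$.

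\medskip
\emph{Positivity.} For $\delta>0$,
\[
\frac d{dt}\int\log(m_\eps+\delta)=\int\frac{|Dm_\eps|^2+(mb)_\eps\cdot Dm_\eps}{(m_\eps+\delta)^2}\ge-\frac14\int\frac{|(mb)_\eps|^2}{(m_\eps+\delta)^2}.
\]
The last integrand is at most $K_\eps/\delta$, and its limit is at most $|b|^2$. Hence
\[
\int\log(m(t)+\delta)\ge\int\log m_0-\frac14\iint|b|^2 .
\]
Letting $\delta\to0$, we see that $m(t)>0$ almost everywhere, for every $t$.

\medskip
\emph{The gradient of $\sqrt m$.} We have
\[
\frac d{dt}\int m_\eps\log m_\eps\le-\frac12\int\frac{|Dm_\eps|^2}{m_\eps}+\frac12\int K_\eps .
\]
The entropy is bounded below, and it is bounded above at $t=0$. So $D\sqrt{m_\eps}$ is bounded in $L^2$, and $D\sqrt m\in L^2$. Setting $F=4|D\sqrt m|^2\in L^1$, we get $|Dm_\eps|^2\le m_\eps F_\eps$.

\medskip
\emph{The energy inequality.} Let $n>\max u_T$. Choose $\phi$ smooth, concave and nondecreasing, with $\phi(y)=y$ for $y\le n$ and $\phi$ constant for large $y$. Then $Z=\phi(u)$ is bounded, and by \eqref{chain},
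\[
-\partial_tZ-\Delta Z\ge\phi'(u)\big(f-H(Du)\big).
\]
Let $S(y)=y/(1+\delta y)$. We have
\[
(\partial_t-\Delta)S(m_\eps)=\dv\big(S'(m_\eps)(mb)_\eps\big)-S''(m_\eps)\,Dm_\eps\cdot\big(Dm_\eps+(mb)_\eps\big).
\]
Testing the inequality for $Z$ with $S(m_\eps)\ge0$, we obtain
\begin{align*}
\int S(m_\eps(0))Z(0)-\int S(m_\eps(T))Z(T)\ \ge{}&\iint\phi'(u)\Big[S(m_\eps)\big(f-H(Du)\big)+S'(m_\eps)(mb)_\eps\cdot Du\Big]\\
&-\|Z\|_\infty\iint m_\eps|S''(m_\eps)|\,(2F_\eps+K_\eps).
\end{align*}
Here $S\le1/\delta$, $y|S''(y)|\le2$ and $|S'(m_\eps)(mb)_\eps|\le(K_\eps/\delta)^{1/2}$, so we may let $\eps\to0$.

Next we let $\delta\to0$. The last integral tends to zero, because $y|S''(y)|\to0$ pointwise. The other terms converge because $mf$ and $m|Du|^2$ are integrable. Since $\phi(y)\le y$ and $\phi(u_T)=u_T$, we arrive at
\[
\int m_0u(0)-\int m(T)u_T\ge\iint\phi'(u)\,m\,(L+f).
\]
Letting $n\to\infty$ gives \eqref{enineq}.
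\end{proof}

\begin{thebibliography}{CGPT15}

\bibitem[Caf82]{Caf} L. Caffarelli. Regularity theorems for weak solutions of some nonlinear systems. \emph{Comm. Pure Appl. Math.}, 35:833--838, 1982.

\bibitem[CG21]{CG} M. Cirant and A. Goffi. Maximal $L^q$-regularity for parabolic Hamilton-Jacobi equations and applications to mean field games. \emph{Ann. PDE}, 7:19, 2021.

\bibitem[CGPT15]{CGPT} P. Cardaliaguet, P. J. Graber, A. Porretta and D. Tonon. Second order mean field games with degenerate diffusion and local coupling. \emph{NoDEA Nonlinear Differential Equations Appl.}, 22:1287--1317, 2015.

\bibitem[CKN82]{CKN} L. Caffarelli, R. Kohn and L. Nirenberg. Partial regularity of suitable weak solutions of the Navier-Stokes equations. \emph{Comm. Pure Appl. Math.}, 35:771--831, 1982.

\bibitem[CLLP12]{CLLP} P. Cardaliaguet, J.-M. Lasry, P.-L. Lions and A. Porretta. Long time average of mean field games. \emph{Netw. Heterog. Media}, 7:279--301, 2012.

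\bibitem[CP20]{CP} P. Cardaliaguet and A. Porretta. An introduction to mean field game theory. In \emph{Mean Field Games}, Lecture Notes in Math. 2281, pages 1--158. Springer, 2020.

\bibitem[GG82]{GG} M. Giaquinta and E. Giusti. On the regularity of the minima of variational integrals. \emph{Acta Math.}, 148:31--46, 1982.

\bibitem[GM18]{GM} P. J. Graber and A. R. M\'esz\'aros. Sobolev regularity for first order mean field games. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:1557--1576, 2018.

\bibitem[GMS13]{GMS} D. A. Gomes, J. Mohr and R. R. Souza. Continuous time finite state mean field games. \emph{Appl. Math. Optim.}, 68:99--143, 2013.

\bibitem[GPS15]{GPS1} D. A. Gomes, E. Pimentel and H. S\'anchez-Morgado. Time-dependent mean-field games in the subquadratic case. \emph{Comm. Partial Differential Equations}, 40:40--76, 2015.

\bibitem[GPS16]{GPS2} D. A. Gomes, E. Pimentel and H. S\'anchez-Morgado. Time-dependent mean-field games in the superquadratic case. \emph{ESAIM Control Optim. Calc. Var.}, 22:562--580, 2016.

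\bibitem[GPV16]{GPV} D. A. Gomes, E. Pimentel and V. Voskanyan. \emph{Regularity Theory for Mean-Field Game Systems}. Springer, 2016.

\bibitem[HMC06]{HMC} M. Huang, R. P. Malham\'e and P. E. Caines. Large population stochastic dynamic games: closed-loop McKean-Vlasov systems and the Nash certainty equivalence principle. \emph{Commun. Inf. Syst.}, 6:221--251, 2006.

\bibitem[Kon26]{Kong} F. Kong. Endpoint maximal regularity for superquadratic Hamilton-Jacobi equations and applications to ergodic mean-field games systems. arXiv:2608.25066, 2026.

\bibitem[Lie96]{Lie} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem[LL07]{LL} J.-M. Lasry and P.-L. Lions. Mean field games. \emph{Jpn. J. Math.}, 2:229--260, 2007.

\bibitem[LSU68]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. American Mathematical Society, 1968.

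\bibitem[Por15]{Por} A. Porretta. Weak solutions to Fokker-Planck equations and mean field games. \emph{Arch. Ration. Mech. Anal.}, 216:1--62, 2015.

\bibitem[Wid71]{Wid} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.}, 5:299--308, 1971.

\end{thebibliography}

\end{document}
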